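\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Pb}{\bar{\mathbf P}}
\newcommand{\Eb}{\bar{\mathbf E}}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[KPZ exponents for a flow of kernels]{The KPZ exponents for a stochastic flow of kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Brownian particle carried by a Gaussian velocity field on the line, white in time and smooth in space, gives rise by filtering to a stochastic flow of kernels. Its large deviation probabilities are conjectured to belong to the Kardar--Parisi--Zhang class. We establish the conjectured exponents, for a field of any fixed strength with compactly supported unimodal covariance, at almost every exponential tilt. The logarithm of the tail probability and the position of the rightmost of exponentially many particles fluctuate on the scale $t^{1/3+o(1)}$, and the tilted paths wander on the scale $t^{2/3+o(1)}$. No exact formula or explicit stationary measure is used.
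\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a space-time white noise, and let $\phi$ be a smooth function, supported in $[-\tfrac12,\tfrac12]$ and not identically zero. The velocity field $V(dt,x)=\int\phi(x-a)W(dt,da)$ is white in time and has spatial covariance $R(z)=\int\phi(a)\phi(a+z)\,da$. A particle which is carried by this field, and has a molecular diffusion of its own, moves according to
\begin{equation}\label{sde}
dX_t=V(dt,X_t)+dB_t,
\end{equation}
where $B$ is a Brownian motion independent of $W$. This is the one-dimensional Kraichnan model. If $X_{s,t}(x)$ is the solution started from $x$ at time $s$, then
\begin{equation}\label{filter}
K_{s,t}(x,A)=\PP\bigl(X_{s,t}(x)\in A\,|\,W\bigr)
\end{equation}
is a stochastic flow of kernels in the sense of Le Jan and Raimond, \cite{LR}. Its $N$-point motion consists of $N$ particles which share $V$ and have independent molecular noises.

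Howitt and Warren, \cite{HW1}, applied the same filtering to a pair of coupled Brownian webs and obtained the erosion flow. It is one of a family of flows whose particles interact only on contact, see \cite{HW2} and \cite{SSS}. Such sticky interactions arise from \eqref{sde} when the correlation length and the molecular diffusivity tend to zero together, \cite{GH}, \cite{W}. All these flows are continuous versions of a random walk in a space-time random environment. At distances of order $\sqrt t$ the kernel \eqref{filter} is the heat kernel up to a local random factor, \cite{DG}. The environment has a much larger effect in the tails.

Barraquand and Corwin, \cite{BC}, found an exactly solvable random walk for which $\log K_{0,t}(0,[vt,\infty))$ has Tracy--Widom fluctuations of order $t^{1/3}$. Its wandering exponent $2/3$ was obtained in \cite{BRS}, and a solvable sticky flow was treated in \cite{BR}. Le Doussal and Thiery, \cite{LT}, conjectured that the same Kardar--Parisi--Zhang (KPZ) behaviour holds for \eqref{sde}, and for the rightmost particle of an $N$-point motion with $N$ exponentially large. Without exact solvability, the results known to us concern degenerate regimes. The KPZ equation appears when the environment becomes weak, \cite{CG}, \cite{BW}, or at distances of order $t^{3/4}$, \cite{DDP}, \cite{P}. For lattice walks the Tracy--Widom law appears in directions approaching the boundary of the accessible cone, \cite{GRSZ}. Here we keep both the environment and the velocity fixed.

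We will see that the limit
\[
\Lambda(\lambda)=\lim_{t\to\infty}\frac1t\,\E\log\int e^{\lambda y}K_{0,t}(0,dy)
\]
exists, and that $\Lambda(\lambda)-\lambda^2/2$ is convex. Call $\lambda>0$ \emph{regular} if, for some $v$,
\begin{equation}\label{regular}
\Lambda(\lambda+\delta)=\Lambda(\lambda)+v\delta+O(\delta^2)\qquad\text{as }\delta\to0.
\end{equation}
Almost every $\lambda>0$ is regular, because a convex function is twice differentiable almost everywhere. Since $\Lambda'(\lambda)-\lambda$ is non-decreasing, the corresponding velocities $v$ form a set of infinite Lebesgue measure. Put $I=\lambda v-\Lambda(\lambda)$.

Our main result, Theorem \ref{main}, applies to every regular $\lambda$ when $R$ is non-increasing on $[0,\infty)$. It states that $\log K_{0,t}(0,[vt,\infty))$ has mean $-tI+O(t^{1/3+\epsilon})$ for every $\epsilon>0$, and that
\begin{equation}
\Var\log K_{0,t}\bigl(0,[vt,\infty)\bigr)=t^{2/3+o(1)}.
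\end{equation}
The rightmost of $\lfloor e^{tI}\rfloor$ particles started from the origin has mean position $vt+O(t^{1/3+\epsilon})$ and variance $t^{2/3+o(1)}$. For independent Brownian particles this variance would stay bounded. Finally, a path weighted by $e^{\lambda X_t}$ deviates from the line $s\mapsto vs$ by $t^{2/3+o(1)}$. The upper bounds hold in every $L^p$ and need no monotonicity of $R$. We do not identify limiting distributions.

The proof starts from an idea of Gu and Quastel, \cite{GQ}. For a polymer in a Gaussian potential, they integrate by parts against the gradient of the free energy. This produces an antisymmetric functional of two paths, to which the time after their first meeting contributes nothing. They then remove the smoothing of the noise and recover the invariant measure of the KPZ equation. Related identities between covariance and coalescence in solvable models are given in \cite{GQX} and \cite{RSZZ}. We keep the smoothing, and show that the contribution from before the meeting is $t^{o(1)}$, from above and from below. The free energy therefore has diffusive increments. This replaces the explicit stationary measure used in \cite{BQS}, and combines with a curvature argument of the kind in \cite{NP} and \cite{AD} to give the exponents.

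The noise in \eqref{sde} is a velocity rather than a potential, and this causes three difficulties. Its effect at a point is proportional to the gradient of the free energy there, which is unbounded. We deal with this by using the free energy itself as the space coordinate. The same gradient can be polynomially small on a window of polynomial size, so for the lower bound we must show that paths do not meet only at such places. Lastly, shear invariance does not determine $\Lambda$, although it does bound its curvature from below.

Section 2 collects basic properties of the flow. Section 3 proves that the free energy has small oscillations on unit intervals. Pairs of tilted paths are studied in Section 4. The upper bounds follow in Section 5, and the lower bounds and the main theorem in Section 6. In Section 7 we indicate what remains open.

\section{Preliminaries on the flow}

We use \cite{K} for stochastic flows and \cite{N} for Malliavin calculus. The maps $X_{s,t}$ form a flow of smooth increasing diffeomorphisms, and we write $J_{s,t}(x)=\partial_xX_{s,t}(x)$. Put $\nu=1+R(0)$ and $\gamma=-R''(0)$. Then $X_{0,t}(x)-x$ and $\log J_{0,t}(x)+\gamma t/2$ are Brownian motions with variance parameters $\nu$ and $\gamma$. For almost every fixed $W$, conjugation by the flow of $V$ alone turns \eqref{sde} into an ordinary stochastic differential equation driven by $B$, with locally elliptic coefficients which are smooth in space. So, given $W$, the process $X$ is strong Markov and has positive transition densities.

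Let $\E_B$ denote expectation over $B$ with $W$ fixed. For $\mu\in\R$ and $\alpha\in\{0,1\}$ define
\[
h^\mu_{s,t}(x)=\log\E_B\bigl[J_{s,t}(x)^\alpha e^{\mu X_{s,t}(x)}\bigr],\qquad u^\mu_{s,t}=\partial_xh^\mu_{s,t},
\]
\[
F_t(\mu)=\E h^\mu_{0,t}(0),\qquad f^\mu_{s,t}(x)=h^\mu_{s,t}(x)-\mu x-F_{t-s}(\mu).
\]
The field $f^\mu_{s,t}$ is centred and stationary, and depends only on the noise during $[s,t]$. Our interest is in $\alpha=0$. The case $\alpha=1$ is included in this section and the next because, with $\alpha$ displayed as a second superscript,
\begin{equation}\label{uformula}
u^{\mu,0}=\mu\exp\bigl(h^{\mu,1}-h^{\mu,0}\bigr).
\end{equation}

The \emph{polymer measure} $\Q^\mu_{x,t}$ is the law of $B$ weighted by $J_{0,t}(x)^\alpha e^{\mu X_{0,t}(x)}$ and normalised, with $W$ fixed. We use the same symbol for its expectation, and write $X_s=X_{0,s}(x)$. Averaging it over $W$ gives a measure $\Pb$, with expectation $\Eb$. By the Jensen and Cauchy--Schwarz inequalities, any event $E$ satisfies
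\begin{equation}\label{escape}
\Pb(E)\le e^{C(1+\mu^2)t}\,\PP(E)^{1/2}.
\end{equation}

Perturbing $B$ at time $s$ displaces $X_s$. The Clark--Ocone formula and Girsanov's theorem therefore show that $\beta_s=B_s-\int_0^su^\mu_{r,t}(X_r)dr$ is a Brownian motion under $\Q^\mu_{x,t}$. When $\alpha=0$ they also give
\begin{equation}\label{natural}
dh^\mu_{s,t}(X_s)=u^\mu_{s,t}(X_s)\,d\beta_s+\tfrac12u^\mu_{s,t}(X_s)^2ds.
\end{equation}
Perturbing $W$ at $(s,a)$ displaces $X_s$ by $\phi(X_s-a)$, and $\log J_{0,s}$ by $\phi'(X_s-a)$. Hence the Malliavin derivative with respect to $W$ is
\begin{equation}\label{malliavin}
\D_{s,a}h^\mu_{0,t}(x)=\Q^\mu_{x,t}\bigl[\phi(X_s-a)u^\mu_{s,t}(X_s)+\alpha\phi'(X_s-a)\bigr].
\end{equation}

Let $k_t(x,z)$ be the density of $\E_B[J_{0,t}(x)^\alpha;X_{0,t}(x)\in dz]$. Exchanging the molecular noises of two paths after they meet shows, as in \cite{KM}, that for $x<y$ and $z<z'$ the determinant $k_t(x,z)k_t(y,z')-k_t(x,z')k_t(y,z)$ is the weight of the pairs of paths which do not meet. Thus
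\[
\ell(z)=\log k_t(y,z)-\log k_t(x,z)
\]
is non-decreasing. It follows that the polymer law of $X_s$ is stochastically increasing in the starting point, and that $h^\mu_{0,t}(y)-h^\mu_{0,t}(x)$ is non-decreasing in $\mu$. Moreover, let $\zeta\ge0$, and consider the two probability measures proportional to $k_t(x,z)\zeta(z)dz$ and $k_t(y,z)\zeta(z)dz$. For $\eta\le\frac12$,
\begin{equation}\label{crossing}
\log\frac{k_t\zeta(y)}{k_t\zeta(x)}\ \begin{cases}\le\ell(c)+2\eta&\text{if both give mass at most $\eta$ to $(c,\infty)$,}\\ \ge\ell(c)-2\eta&\text{if both give mass at most $\eta$ to $(-\infty,c)$.}\end{cases}
\end{equation}

We need three symmetries. First, $h^\mu(x)$ and $h^{-\mu}(-x)$ have the same law as processes. Second, the weight $e^{\mu B_t-\mu^2t/2}$ gives $B$ a drift $\mu$, which can be removed by a shear that preserves the law of $V$. Consequently
\begin{equation}\label{convex}
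F_t(\mu)-\tfrac12\mu^2t=\E\log\E_B\bigl[J_{0,t}(0)^\alpha e^{\mu(X_{0,t}(0)-B_t)}\bigr]\quad\text{is convex in $\mu$.}
\end{equation}
Third, since $R'(0)=0$, the map $x\mapsto-X_{0,t}^{-1}(-x)$ is generated by an equation of the form \eqref{sde} with the time of the noises reversed. Its kernel $\tilde K_{0,t}$ has the same law as $K_{0,t}$, and
\begin{equation}\label{reversal}
K_{0,t}\bigl(x,[z,\infty)\bigr)=\tilde K_{0,t}\bigl(-z,[-x,\infty)\bigr).
\end{equation}

\begin{lemma}\label{conc}
For $p\ge2$ we have $\|f^\mu_{0,t}(0)\|_p\le C(1+|\mu|)\sqrt{pt}$. Furthermore there is a constant $C_0\ge1$ such that, for large $b$ and $t,|\mu|\le e^b$, with probability at least $1-e^{-2b}$,
\begin{equation}\label{level}
\sup_{|z|\le e^{5b}}|f^\mu_{0,t}(z)|\le C_0(1+|\mu|)\sqrt{b\,(t\vee1)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $m=(1+|\mu|)^2t$, and write $h=h^\mu_{0,t}(0)=\log\E_Be^\xi$, where $\xi$ is Gaussian with mean and variance $O(m)$. For $k\ge1$ Jensen's inequality gives $\E e^{\pm kh}\le\E e^{\pm k\xi}\le e^{Ck^2m}$. If $p\ge m$, the choice $k=\sqrt{p/m}$ yields $\|h\|_p\le C\sqrt{pm}$. The same holds for $\tilde h=\log\E_Be^{2\xi}$.

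The relative entropy of $\Q=\Q^\mu_{0,t}$ with respect to Wiener measure is
\[
\tfrac12\Q\int_0^tu^\mu_{s,t}(X_s)^2ds=\Q[\xi]-h\le\tilde h-2h.
\]
So \eqref{malliavin} gives $|\D h|^2\le\gamma t+2R(0)(\tilde h-2h)$, where $|\cdot|$ is the norm of $L^2(ds\,da)$. If $2\le p<m$, the right side has $L^m$ norm at most $Cm$. The Gaussian Poincar\'e inequality $\|h-\E h\|_p\le C\sqrt p\,\||\D h|\|_p$, see \cite{Pi}, completes the proof of the first assertion.

As a function of $t$, the field $h=h^\mu_{-t,0}$ solves the It\^o equation
\[
dh=\tfrac12\bigl(\nu h''+(h')^2-\alpha\gamma\bigr)dt+h'\,dV+\alpha\,dV',
\]
with $V$ reversed in time. This is the logarithm of the backward equation for the flow. Its gradient $u$ is stationary in space, so It\^o's formula gives
\[
\frac{d}{dt}F_t=\tfrac12\E u^2-\tfrac12\alpha\gamma,\qquad\frac d{dt}\E u^2=-\E(u')^2+\gamma\E u^2+\alpha R''''(0).
\]
The first identity bounds the time integral of $\E u^2$ by $Cm$. With the second, this gives $\E u^2\le C(1+\mu^2)(1+t)\le Ce^{3b}$.

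Now divide $[-e^{5b},e^{5b}]$ into cells of length about $e^{-20b}$. By the Cauchy--Schwarz and Markov inequalities, the probability that $f$ oscillates by more than $1$ on some cell is at most $Ce^{-15b}\E u^2\le Ce^{-12b}$. At the $O(e^{25b})$ endpoints of the cells we apply the first assertion with $p=b$, and take $C_0$ large.
\end{proof}

\section{A regularity result}

The aim of this section is to show that, on a window of polynomial size, $h$ oscillates by only $o(\log t)$ on each unit interval. A bound $O(\log t)$ would not be enough, because the oscillation will later be exponentiated. The method is to compare increments at different tilts, as in \cite{CP}, repeatedly along dyadic times. We begin with two deterministic lemmas.

\begin{lemma}\label{split}
Let $0<s\le t$. Suppose that $|f^\mu_{s,t}|\le\sigma$ on $[-N,N]$, and that both $\Q^\mu_{x,s}$ and $\Q^\mu_{x,t}$ give mass at most $\eta\le\frac12$ to $\{|X_s|>N\}$. Then
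\begin{equation}\label{split1}
\bigl|h^\mu_{0,t}(x)-h^\mu_{0,s}(x)-F_{t-s}(\mu)\bigr|\le\sigma+1,
\end{equation}
and, for all real $\delta$ and $c$,
\begin{equation}\label{split2}
\Q^\mu_{x,t}\bigl(\delta(X_s-c)\ge0\bigr)\le\eta+2\exp\bigl\{2\sigma+h^{\mu+\delta}_{0,s}(x)-h^\mu_{0,s}(x)-\delta c\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
The law of $X_s$ under $\Q^\mu_{x,t}$ has density
\[
z\mapsto\exp\bigl\{h^\mu_{0,s}(x)+F_{t-s}(\mu)+f^\mu_{s,t}(z)-h^\mu_{0,t}(x)\bigr\}
\]
with respect to its law under $\Q^\mu_{x,s}$. Integrating over $[-N,N]$ gives \eqref{split1}, and shows that the density is at most $2e^{2\sigma}$ there. Chebyshev's inequality under $\Q^\mu_{x,s}$ then gives \eqref{split2}.
\end{proof}

Define $\Omega(\mu,t)=\sup_{0\le x\le y\le1}\{h^\mu_{0,t}(y)-h^\mu_{0,t}(x)\}$, which is non-decreasing in $\mu$.

\begin{lemma}\label{compare}
Let $s,\sigma\ge1$ and $\delta>0$ satisfy $\delta^2s\ge32\sigma$. Suppose that the hypotheses of Lemma \ref{split} hold for all $x\in[0,1]$, with $\eta\le\frac14$. Suppose also that $G(\mu')-s\mu'^2/2$ is a convex function of $\mu'$, and that
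\[
|h^{\mu'}_{0,s}(x)-\mu'x-G(\mu')|\le\sigma\qquad\text{for }x\in[0,1],\ \mu'\in\{\mu,\mu+\delta,\mu+2\delta\}.
\]
Then $\Omega(\mu,t)\le\Omega(\mu+2\delta,s)+2\eta+6e^{-4\sigma}$.
\end{lemma}

\begin{proof}
Take $c=\frac12+\{G(\mu+2\delta)-G(\mu)\}/(2\delta)$. The second difference of $G$ at the three tilts is at least $\delta^2s$, and $\delta s\ge2$. So for $x\in[0,1]$, \eqref{split2} gives
\[
\Q^\mu_{x,t}(X_s\ge c)\le\eta+2\exp\{4\sigma+\delta/2-\delta^2s/2\}\le\eta+2e^{-4\sigma}.
\]
Similarly Chebyshev's inequality gives $\Q^{\mu+2\delta}_{x,s}(X_s\le c)\le e^{-4\sigma}$. Apply the two cases of \eqref{crossing} to the kernel $k_s$.
\end{proof}

\begin{proposition}\label{local}
Let $\mu$ range over a bounded set and let $\epsilon>0$. For all large $b$ and all $t\le e^b$,
\[
\PP\bigl(\Omega(\mu,t)>\epsilon b\bigr)\le e^{-b}.
\]
\end{proposition}

\begin{proof}
We call \eqref{level} a bound at level $b$. We will use $O(b)$ such bounds, and also some bounds at a level $b'$ which is a small fixed multiple of $b$. Lemma \ref{split} will be used with $(N,\eta)$ equal to $(e^{5b},e^{-b})$ or $(e^{5b'},e^{-b'})$. By \eqref{escape} and monotonicity in $x$, its hypothesis on $\{|X_s|>N\}$ holds for all $x\in[0,1]$ outside an event of probability $e^{-2b}$. We assume that these hypotheses and the bounds at level $b$ all hold. This excludes an event of probability $O(be^{-2b})$.

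Let $t_j=2^{-j}t$, for those $j\ge0$ with $t_j\ge1$. Define tilts by $\mu_0=1+|\mu|$ and
\[
\sqrt{\mu_j}=\sqrt{\mu_{j-1}}+16\sqrt{C_0}\,(b/t_j)^{1/4}.
\]
There is a constant $C_1$ such that $\mu_j\le C_1\sqrt{1\vee(b/t_j)}$. Put $2\delta=\mu_j-\mu_{j-1}$ and $\sigma=2C_0\mu_j\sqrt{bt_j}$. Then $\delta^2t_j\ge32\sigma$ and $\sigma\ge b$. So Lemma \ref{compare} applies with times $t_j<t_{j-1}$, tilt $\mu_{j-1}$ and $G=F_{t_j}$. Adding the errors, we obtain
\begin{equation}\label{chain}
\Omega(\mu,t)\le\Omega(\mu_j,t_j)+1\qquad\text{for every }j.
\end{equation}

On its own this bounds $\Omega(\mu,t)$ by a constant times $b$. To gain the factor $\epsilon$ we look for one scale at which the noise is much smaller than level $b$ permits. Let $q$ be a power of $2$ with $q\ge C_1^2/\epsilon$. Consider a time $s=t_j$ with $q\le s\le t/q$, which stays bounded as $b$ grows. Let $\bar\mu$ be the tilt belonging to the time $qs$ in \eqref{chain}, and now put
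\[
\delta=\sqrt{\epsilon b/s},\qquad\sigma=\epsilon b/32.
\]
For large $b$ we have $1\le\bar\mu\le\delta$. Let $\mu'$ range over $\bar\mu,\bar\mu+\delta,\bar\mu+2\delta$, and let $E_s$ be the event that $f^{\bar\mu}_{s,qs}$ and the three fields $f^{\mu'}_{s/q,s}$ satisfy their bounds at level $b'$. On $E_s$,
\[
|f^{\bar\mu}_{s,qs}|\le2C_0C_1\sqrt{bb'},\qquad|f^{\mu'}_{s/q,s}|\le4C_0\sqrt{\epsilon bb'},\qquad|f^{\mu'}_{0,s/q}|\le4C_0b\sqrt{\epsilon/q},
\]
the last being a bound at level $b$. Choose $q$ large and $b'/b$ small, depending on $\epsilon$, so that all three are at most $\sigma/3$. By \eqref{split1}, the hypotheses of Lemma \ref{compare} then hold with times $s<qs$ and $G=F_{s/q}+F_{s-s/q}$. Hence on $E_s$, for large $b$,
\[
\Omega(\mu,t)\le\Omega(\bar\mu,qs)+1\le\Omega(\bar\mu+2\delta,s)+2\le3\delta+2\sigma+2\le\epsilon b.
\]

The event $E_s$ depends only on the noise during $[s/q,qs]$, and fails with probability at most $e^{-b'}$. Let $n=\lceil2b/b'\rceil$, which does not depend on $b$. If $t\ge2q^{2n}$, there are $n$ admissible times $s\le2q^{2n}$ whose intervals do not overlap. Their events are independent, and all of them fail with probability at most $e^{-2b}$. If $t<2q^{2n}$, the result is immediate from \eqref{level}.
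\end{proof}

From now on $\alpha=0$, $t$ is large, the time horizon is some $T\le t$, and $\mu$ ranges over a compact subset of $(0,\infty)$. Thus $h^\mu$ is increasing. We write
\[
\xi\prec a\qquad\text{if}\qquad\|\xi\|_p\le C_{p,\epsilon}\,t^\epsilon a\quad\text{for all }p<\infty,\ \epsilon>0,
\]
uniformly in the other parameters. For functionals of polymers the norm is taken under $\Pb$. The relation is preserved by maxima over polynomially many values of a parameter. An event is \emph{overwhelmingly likely} if its complement has probability $O(t^{-n})$ for every $n$. If $a\ge1$ and $\xi\prec t^n$ for some $n$, then $\xi\prec a$ holds exactly when $|\xi|\le t^\epsilon a$ is overwhelmingly likely for every $\epsilon$.

Abbreviate $u^\mu_{s,T}$ to $u_s$. Let $\Theta_s(z)$ be the sum of the oscillations of $h^{\mu,0}_{s,T}$ and $h^{\mu,1}_{s,T}$ on $[z-1,z+1]$. By \eqref{uformula},
\begin{equation}\label{harnack}
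e^{-\Theta_s(z)}u_s(z)\le u_s(z')\le e^{\Theta_s(z)}u_s(z)\qquad\text{if }|z'-z|\le1.
\end{equation}
Since $\int_z^{z+1}u_s\le\Theta_s(z)$, this also gives $u_s(z)\le e^{2\Theta_s(z)}$. Proposition \ref{local} and its reflection show that $\sup_{[n,n+1]}e^{\Theta_s}\prec1$. By \eqref{escape}, $\sum_n\Pb(n\le X_s<n+1)^{1-1/q}\le C_qt^{1/q}$ for every $q>1$. H\"older's inequality, with $q$ large, now yields
\begin{equation}\label{along}
e^{\Theta_s(X_s)}\prec1\qquad\text{and}\qquad u_s(X_s)\prec1.
\end{equation}

\section{Pairs of polymers}

Let $X$ and $Y$ be polymers from $x$ and $y$ in the same environment, independent under $\Q=\Q^\mu_{x,T}\otimes\Q^\mu_{y,T}$. We continue to write $\Pb$ for the average over $W$. Let $\tau$ be their first meeting time, or $T$ if they do not meet. Define the random variable
\begin{equation}\label{Adef}
A(x,y)=-\Q\int_0^\tau R'(Y_s-X_s)\,u_s(X_s)\,u_s(Y_s)\,ds,
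\end{equation}
which satisfies $A(y,x)=-A(x,y)$. In this section $f$ stands for $f^\mu_{0,T}$. The following is the counterpart for transport noise of the identity and the cancellation in \cite{GQ}.

\begin{proposition}\label{ibp}
If $\Phi=\Phi(f(x_1),\dots,f(x_n))$ is a polynomial, then
\[
\E\bigl[\Phi\,f'(y)\bigr]=-\sum_{i=1}^n\E\bigl[\partial_i\Phi\;A(x_i,y)\bigr].
\]
\end{proposition}

\begin{proof}
The kernels in the Wiener chaos expansion of $f(y)$ are those of $f(0)$ with every space variable translated by $y$. By \eqref{malliavin}, $\partial_a\D_{s,a}f(y)$ is square integrable, so these kernels have square integrable derivatives in each space variable. Differentiating in $y$, and using the symmetry of the kernels, we obtain
\[
\E\bigl[\Psi f'(y)\bigr]=-\E\iint\D_{s,a}\Psi\;\partial_a\D_{s,a}f(y)\,ds\,da
\]
whenever $\Psi$ belongs to a single chaos. By linearity and density this extends to $\Psi=\Phi$. Insert \eqref{malliavin} and use $\int\phi(z-a)\phi'(z'-a)da=R'(z'-z)$. This gives the asserted formula, but with the integral in \eqref{Adef} taken over $[0,T]$. After time $\tau$ the two polymers are exchangeable under $\Q$, while the integrand is integrable and antisymmetric. So the interval $[\tau,T]$ contributes nothing.
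\end{proof}

To estimate $A$ we measure the distance between the polymers by means of the free energy. For $x<y$ put
\[
\Delta_s=h^\mu_{s,T}(Y_s)-h^\mu_{s,T}(X_s),
\]
which is positive before $\tau$. By \eqref{natural}, under $\Q$ it has bracket $d\langle\Delta\rangle_s=\{u_s(X_s)^2+u_s(Y_s)^2\}ds$, and its drift is bounded in absolute value by $\frac12d\langle\Delta\rangle_s$. This gives bounds which do not depend on the environment.

\begin{lemma}\label{occupation}
Let $\rho\le\tau$ be a stopping time, and let $\Q_\rho$ denote $\Q$ conditioned on the past at $\rho$. For $d>0$,
\[
\Q_\rho\int_\rho^\tau\one_{(\Delta_s<d)}\,d\langle\Delta\rangle_s\le2e^d(\Delta_\rho\wedge1),\qquad\Q_\rho\Bigl(\sup_{[\rho,\tau]}\Delta\ge1\Bigr)\le2(\Delta_\rho\wedge1).
\]
\end{lemma}

\begin{proof}
The non-decreasing function $\psi(z)=\int_0^z(e^{d-w}-1)^+dw$ satisfies $0\le\psi(z)\le e^d(z\wedge1)$ and $\psi''+\psi'=-\one_{(z<d)}$. So $\psi(\Delta)+\frac12\int\one_{(\Delta<d)}d\langle\Delta\rangle$, stopped at $\tau$, is a non-negative supermartingale. This proves the first bound. The second follows from the supermartingale $1-e^{-\Delta}$.
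\end{proof}

\begin{theorem}\label{diffusive}
For $r>0$,
\begin{equation}\label{incr}
f(r)-f(0)\prec\sqrt r,\qquad\Var\bigl(f(r)-f(0)\bigr)=2\int_0^r\E A(0,y)\,dy.
\end{equation}
Fix any $v$, and put $M=\max_{s\le T}|X_s-vs|$ for the polymer from $0$. Then $\Var f(0)\prec1+\Eb M$. Moreover, if $M\prec\xi$ for some $\xi\ge1$, then $f(0)\prec\sqrt\xi$.
\end{theorem}

\begin{proof}
Let $\pi(y)$ be the $\Pb$-probability that the polymers from $0$ and $y>0$ come within distance $1$. Only times at which they are this close contribute to \eqref{Adef}, and at such times $\Delta_s\le\Theta_s(X_s)$. For the times with $\Delta_s<\epsilon\log t$, apply Lemma \ref{occupation} from the first time that the distance is at most $1$. The remaining times contribute at most a constant multiple of
\[
\int_0^Tu_s(X_s)u_s(Y_s)\one_{(\Theta_s(X_s)\ge\epsilon\log t)}\,ds,
\]
which is $\prec t^{-2}$ by \eqref{along}. Thus, for all $p\ge1$ and $\epsilon>0$,
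\begin{equation}\label{Abound}
\|A(0,y)\|_p\le C\bigl(t^\epsilon\pi(y)^{1/p}+t^{-1}\pi(y)^{1/2p}\bigr).
\end{equation}
In particular $A\prec1$.

Put $Z=f(r)-f(0)=\int_0^rf'(y)dy$. For integer $p\ge1$, Proposition \ref{ibp} gives
\[
\E Z^{2p}=(2p-1)\int_0^r\E\bigl[Z^{2p-2}\{A(0,y)+A(y,r)\}\bigr]dy.
\]
With H\"older's inequality and stationarity, this proves \eqref{incr}. In the same way
\[
\E f(0)^{2p}-\E\bigl[f(0)^{2p-1}f(r)\bigr]=(2p-1)\int_0^r\E\bigl[f(0)^{2p-2}A(0,y)\bigr]dy.
\]
Translations of white noise are mixing, so the second term on the left tends to zero as $r\to\infty$. Hence
\[
\|f(0)\|_{2p}^2\le(2p-1)\int_0^\infty\|A(0,y)\|_p\,dy.
\]
Now $\pi(y)\le2\Pb(2M+1\ge y)$. Therefore $\int_0^\infty\pi\le C(1+\Eb M)$ and $\int_0^\infty\pi^{1/2p}\le C(1+\|M\|_{4p})$. Since $M\prec t$ by \eqref{escape}, both remaining assertions follow from \eqref{Abound}.
\end{proof}

\section{The upper bounds}

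From here on we use Lemma \ref{split} with $N=t^3$ and $\eta=e^{-t}$. By \eqref{escape}, its hypothesis on $\{|X_s|>N\}$ is overwhelmingly likely. Taking expectations in \eqref{split1} and using Lemma \ref{conc}, we find that $|F_t-F_s-F_{t-s}|\le Ct^{2/3}$ for each fixed real tilt. By the usual lemma on nearly additive functions, $\Lambda=\lim F_t/t$ exists. By \eqref{convex}, $\Lambda(\mu)-\mu^2/2$ is convex.

For the rest of the paper we fix a regular $\lambda>0$ and take $v$ from \eqref{regular}. For $|\delta|\le\lambda$,
\begin{equation}\label{curv}
\tfrac12\delta^2\le\Lambda(\lambda+\delta)-\Lambda(\lambda)-v\delta\le C\delta^2.
\end{equation}

\begin{theorem}\label{upper}
Uniformly in $T\le t$ and $|\mu-\lambda|\le\lambda/2$,
\[
h^\mu_{0,T}(0)-T\Lambda(\mu)\prec t^{1/3}+\sqrt{|\mu-\lambda|t},\qquad\max_{s\le T}|X_s-vs|\prec t^{2/3}+|\mu-\lambda|t.
\]
Moreover, for each small $\epsilon>0$ and $s\le T\le t$, it is overwhelmingly likely that
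\begin{equation}\label{localise}
\Q^\lambda_{0,T}\bigl(|X_s-vs|\ge t^{2/3+\epsilon}\bigr)\le\exp(-t^{1/3+\epsilon/2}).
\end{equation}
\end{theorem}

\begin{proof}
For $\frac13\le a\le\frac12$, let $H(a)$ be the statement that, in the above range,
\[
f^\mu_{0,T}(0)\prec\sigma_t(\mu):=t^a+\sqrt{|\mu-\lambda|t}.
\]
Lemma \ref{conc} gives $H(\frac12)$. Assume $H(a)$. Since $h^\mu$ is increasing, the same bound holds for the supremum of $|f^\mu_{s,T}|$ over $[-t^3,t^3]$. So \eqref{split1} gives $|F_{2T}(\mu)-2F_T(\mu)|\le C_\epsilon t^\epsilon\sigma_t(\mu)$. Apply this to $(2^jT,2^jt)$ and sum over $j\ge0$ with weights $2^{-j-1}$. We obtain $F_T(\mu)-T\Lambda(\mu)\prec\sigma_t(\mu)$, and hence
\begin{equation}\label{centred}
h^\mu_{0,T}(0)-T\Lambda(\mu)\prec\sigma_t(\mu).
\end{equation}

Suppose that $|\mu-\lambda|\le\lambda/4$, and put $\delta=\max\{|\mu-\lambda|,t^{(a-1)/2}\}$. As $\delta\ge t^{-1/3}$, we have $\sigma_t(\mu')\le C\delta^2t$ whenever $|\mu'-\lambda|\le2\delta$. By \eqref{curv} and \eqref{centred},
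\[
h^{\mu\pm\delta}_{0,s}(0)-h^\mu_{0,s}(0)\mp\delta vs\prec\delta^2t.
\]
It follows from \eqref{split2} that, for small $\epsilon>0$, it is overwhelmingly likely that
\begin{equation}\label{loc2}
\Q^\mu_{0,T}\bigl(|X_s-vs|\ge\delta t^{1+\epsilon}\bigr)\le2e^{-t}+\exp\bigl(-\tfrac12\delta^2t^{1+\epsilon}\bigr).
\end{equation}
By \eqref{escape}, the oscillation of $X$ on a unit time interval is $\prec\sqrt t$. Thus $M\prec\delta t$, and Theorem \ref{diffusive} gives
\[
f^\mu_{0,T}(0)\prec\sqrt{\delta t}\le t^{(1+a)/4}+\sqrt{|\mu-\lambda|t}.
\]
When $|\mu-\lambda|>\lambda/4$, this bound and the one for $M$ already follow from Lemma \ref{conc} and \eqref{escape}. We have shown that $H(a)$ implies $H((1+a)/4)$. The iterates tend to $\frac13$, so $H(\frac13)$ holds by the definition of $\prec$. The estimates above, with $a=\frac13$, are the assertions of the theorem.
\end{proof}

The lower bound in \eqref{curv} separates polymers with different tilts. Let $\delta=t^{-1/3+\epsilon}$ with $\epsilon$ small, and let $T\in[t/2,t]$. The fluctuations $\sqrt{\delta t}$ are smaller than $\delta^2T$ by a power of $t$. So by Chebyshev's inequality it is overwhelmingly likely that
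\begin{multline}\label{separate}
\Q^{\lambda\pm\delta}_{0,T}\bigl(\pm(X_T-vT)\le\delta T/4\bigr)\\
\le\exp\bigl\{h^\lambda_{0,T}(0)-h^{\lambda\pm\delta}_{0,T}(0)\pm\delta vT+\delta^2T/4\bigr\}\le e^{-\delta^2T/8}.
\end{multline}

We now pass to tail probabilities. Define
\[
g(x,z)=\log K_{0,t}\bigl(x,[z,\infty)\bigr)+\lambda(z-x)-t\Lambda(\lambda).
\]

\begin{proposition}\label{tail}
Uniformly in $|c-vt|\le2t^{2/3}$, we have $g(0,c)\prec t^{1/3}$.
\end{proposition}

\begin{proof}
Chebyshev's inequality gives
\begin{equation}\label{gupper}
g(x,z)\le h^\lambda_{0,t}(x)-\lambda x-t\Lambda(\lambda),
\end{equation}
and the supremum of the right side over $0\le x\le t$ is $\prec t^{1/3}$. For a crude lower bound, give $B$ a large drift $a$. Outside a set of environments of probability $2e^{-a^2t/8\nu}$, the event $X_t\ge c$ then has conditional probability at least $\frac12$. By the Cauchy--Schwarz inequality this forces $K_{0,t}(0,[c,\infty))\ge\frac14e^{-a^2t}$. Hence $g(0,c)\prec t$, and it is enough to prove a lower bound which is overwhelmingly likely. All statements below are meant in this sense.

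Let $\delta=t^{-1/3+\epsilon}$. By \eqref{separate} and Theorem \ref{upper}, there is a point $z\in[c,vt+\delta t^{1+\epsilon}]$ with $\Q^{\lambda+\delta}_{0,t}(z\le X_t\le z+1)\ge1/t$. For this point,
\[
g(0,z)\ge h^{\lambda+\delta}_{0,t}(0)-t\Lambda(\lambda)-\delta z-C\log t\ge-t^{1/3+4\epsilon}.
\]
The tilt $\lambda-\delta$ gives the same bound at some point of $[vt-\delta t^{1+\epsilon},c]$. By \eqref{reversal}, the processes $g(x,c)$ and $g(0,c-x)$, indexed by $x$, have the same law. So there is also a point $x\in[0,t]$ with $g(x,c)\ge-t^{1/3+4\epsilon}$. Since $x\ge0$ and $z\ge c$, the monotonicity of $\ell$ gives
\[
g(0,c)\ge g(0,z)+g(x,c)-g(x,z).
\]
By \eqref{gupper} the right side is at least $-3t^{1/3+4\epsilon}$.
\end{proof}

\section{The lower bounds}

We can now state the full result. Recall that $I=\lambda v-\Lambda(\lambda)$, which is at least $\lambda^2/2$.

\begin{theorem}\label{main}
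Suppose that $R$ is non-increasing on $[0,\infty)$ and that $\lambda>0$ is regular. Let $X^*_t$ be the largest coordinate at time $t$ of the $\lfloor e^{tI}\rfloor$-point motion started from the origin. Then each of
\[
\log\int e^{\lambda y}K_{0,t}(0,dy)-t\Lambda(\lambda),\qquad\log K_{0,t}\bigl(0,[vt,\infty)\bigr)+tI,\qquad X^*_t-vt
\]
is $\prec t^{1/3}$ and has variance $t^{2/3+o(1)}$. For the polymer with tilt $\lambda$ and horizon $t$,
\[
\Eb\max_{s\le t}|X_s-vs|=t^{2/3+o(1)}.
\]
\end{theorem}

The proof needs two lemmas and a lower bound on $A$. The first lemma shows that increments over short distances hardly depend on the distant future, and that nearby polymers meet. Write $\nabla\psi=\psi(r)-\psi(0)$.

\begin{lemma}\label{sandwich}
Let $\delta=t^{-1/3+\epsilon}$ with $\epsilon>0$ small, let $0<r\le t^{2/3}$, and let $|c-vt|\le t^{2/3}$. Put $U=\nabla h^{\lambda+\delta}_{0,t/2}-\nabla h^{\lambda-\delta}_{0,t/2}$, so that $U\ge0$ and $\E U=2\delta r$. The following are overwhelmingly likely.
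\begin{itemize}
\item[(i)] Each of $\nabla h^\lambda_{0,t/2}$, $\nabla h^\lambda_{0,t}$ and $\nabla\log K_{0,t}(\cdot,[c,\infty))$ lies between $\nabla h^{\lambda-\delta}_{0,t/2}-1/t$ and $\nabla h^{\lambda+\delta}_{0,t/2}+1/t$.
\item[(ii)] For the polymers from $0$ and $r$, with tilt $\lambda$ and horizon $t$, we have $\Q(\tau>t/2)\le U+1/t$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $T=t/2$ and $c_\pm=vT\pm\delta T/8$, and let $\ell(z)=\log\{k_T(r,z)/k_T(0,z)\}$. Consider paths started from either $0$ or $r$. By \eqref{separate}, the polymers with horizon $T$ and tilts $\lambda+\delta$ and $\lambda-\delta$ end respectively above $c_+$ and below $c_-$, except with probability $t^{-2}$. By \eqref{localise}, those with tilt $\lambda$ and horizon $T$ or $t$ have $X_T\in[c_-,c_+]$, except with probability $\exp(-t^{1/3+\epsilon/4})$. The law of the path from $x$ conditioned on $X_t\ge c$ has density at most
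\[
\exp\{h^\lambda_{0,t}(x)-\lambda x-t\Lambda(\lambda)-g(x,c)\}\le\exp(t^{1/3+\epsilon/8})
\]
with respect to $\Q^\lambda_{x,t}$. So it too has $X_T\in[c_-,c_+]$, except with probability $t^{-2}$.

Now \eqref{crossing} shows that, up to errors $2t^{-2}$, the three increments in (i) lie in $[\ell(c_-),\ell(c_+)]$, and this interval lies between the increments of $h^{\lambda\pm\delta}_{0,T}$. This proves (i), and also that $\ell(c_+)-\ell(c_-)\le U+4t^{-2}$. If $p_0$ and $p_r$ are the densities at time $T$ of the polymers in (ii), the determinant formula of Section 2 reads
\[
\Q(\tau>T)=\iint_{z<z'}p_0(z)p_r(z')\bigl(1-e^{\ell(z)-\ell(z')}\bigr)dz\,dz'.
\]
This is at most $\ell(c_+)-\ell(c_-)+2t^{-2}$.
\end{proof}

Next we describe the same two polymers when the future of the environment is not known. Let $\G_s$ be generated by $W$ and the two molecular noises up to time $s$, and put $S=Y-X$.

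\begin{lemma}\label{annealed}
Under $\Pb$, the process $S$ is a $(\G_s)$-semimartingale with bracket $2(\nu-R(S_s))ds$ and drift $\Eb[b_s|\G_s]\,ds$, where
\[
|b_s|\le C\bigl\{e^{\Theta_s(X_s)}u_s(X_s)+e^{\Theta_s(Y_s)}u_s(Y_s)\bigr\}.
\]
\end{lemma}

\begin{proof}
With respect to the law of the three independent noises, $\Pb$ has density
\[
\Gamma=\exp\{\lambda X_t+\lambda Y_t-h^\lambda_{0,t}(0)-h^\lambda_{0,t}(r)\}.
\]
By the Clark--Ocone formula and Girsanov's theorem, the drift of each noise under $\Pb$ is the $\Pb$-conditional expectation, given $\G_s$, of the corresponding Malliavin derivative of $\log\Gamma$. The derivatives of $\lambda X_t$ with respect to $B$ and $W$ are $\lambda J_{s,t}(X_s)$ and $\phi(X_s-a)\lambda J_{s,t}(X_s)$. Conditioning first on $W$ and $\G_s$ replaces $\lambda J_{s,t}(X_s)$ by $u_s(X_s)$, and likewise for $Y$. Using \eqref{malliavin} for the other terms, we obtain the stated drift with
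\begin{multline*}
b_s=\bigl(\nu-R(S_s)\bigr)\bigl(u_s(Y_s)-u_s(X_s)\bigr)\\
-\int\bigl\{R(Y_s-z)-R(X_s-z)\bigr\}u_s(z)\bigl\{\Q(X_s\in dz)+\Q(Y_s\in dz)\bigr\}.
\end{multline*}
Since $R$ is supported in $[-1,1]$, the bound follows from \eqref{harnack}.
\end{proof}

When $R$ is non-increasing on $[0,\infty)$ and $x<y$, every time before $\tau$ makes a non-negative contribution to $A(x,y)$. The contribution could still be tiny if $u$ were tiny wherever the polymers approach each other. But then, by the preceding lemma, $S$ would be almost a martingale. It would have a fair chance of becoming large, and this forces $\Delta$ to be large. The next proof makes this argument precise.

\begin{proposition}\label{charge}
Suppose that $R$ is non-increasing on $[0,\infty)$, and take tilt $\lambda$ and horizon $t$. For every $\epsilon>0$ and all large $t$, we have $\E A(0,r)\ge t^{-\epsilon}$ for all $1\le r\le t^{1/4}$.
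\end{proposition}

\begin{proof}
Choose $a\in(0,1)$ with $R'(a)<0$. Let $\rho$ be the first time that $S=a$, and let $E=\{\rho\le t/2\}$. By Lemma \ref{sandwich}(ii), $\Pb(E)\ge\frac12$. Fix a small $\epsilon>0$. We first show that
\begin{equation}\label{mbound}
m:=\Eb[\Delta_\rho\wedge1;E]\ge t^{-17\epsilon}.
\end{equation}
By \eqref{along}, the increments of both $S$ and $\Delta$ over a time $\eta\le1$ are $\prec\sqrt\eta$. Kolmogorov's criterion therefore gives
\begin{equation}\label{holder}
\sup_{0<s'-s\le1}\frac{|S_{s'}-S_s|+|\Delta_{s'}-\Delta_s|}{(s'-s)^{1/3}}\prec1.
\end{equation}

Let $E'$ be the part of $E$ on which either $\sup_{[\rho,\tau]}\Delta\ge1$ or $\langle\Delta\rangle_\tau-\langle\Delta\rangle_\rho\ge\sqrt m$. By Lemma \ref{occupation} with $d=1$, we have $\Pb(E')\le C\sqrt m$. Put $L=\lceil t^\epsilon\rceil$ and $\rho'=(\lceil\rho\rceil+L)\wedge\tau$. Apply It\^o's formula in the filtration $(\G_s)$ to
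\[
\chi_s=S_s^3-6(s-\rho)S_s,\qquad\rho\le s\le\rho'.
\]
Since $\nu-R\ge1$ and $S\ge0$ on this interval, Lemma \ref{annealed} gives
\begin{equation}\label{ito}
\tfrac12a^3\le\Eb\Bigl[\chi_{\rho'}+\int_\rho^{\rho'}\bigl(3S_s^2+6(L+1)\bigr)|b_s|\,ds;\,E\Bigr].
\end{equation}
The variable inside the expectation is $\prec L^3$, by \eqref{along} and \eqref{holder}. So $E'$ contributes at most $Ct^\epsilon L^3m^{1/4}$. On $E\setminus E'$, the Cauchy--Schwarz inequality gives
\[
\int_\rho^{\rho'}|b_s|\,ds\le Cm^{1/4}\Bigl(\int_\rho^{\rho'}\bigl(e^{2\Theta_s(X_s)}+e^{2\Theta_s(Y_s)}\bigr)ds\Bigr)^{1/2}.
\]
Hence the integral in \eqref{ito} contributes at most $Ct^\epsilon L^3m^{1/4}$ there as well.

It remains to consider $\chi_{\rho'}$ on $E\setminus E'$. If $\chi_{\rho'}>0$, then $\rho'$ is an integer and $S_{\rho'}\ge\sqrt{6L}$. By \eqref{incr} it is overwhelmingly likely that $h^\lambda_{n,t}(z+\sqrt L)-h^\lambda_{n,t}(z)\ge1$ for all integers $0\le n<t$ and $|z|\le2t^2$. By \eqref{escape} it is overwhelmingly likely that $\sup|X|\le t^2$. On these events $\chi_{\rho'}>0$ implies $\Delta_{\rho'}\ge1$, which is excluded on $E\setminus E'$. Thus \eqref{ito} gives $\frac12a^3\le Ct^{4\epsilon}m^{1/4}+o(1)$, and \eqref{mbound} follows.

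The event $E\cap\{\Delta_\rho\ge m/2\}$ has probability at least $m/2$. Put $\eta=m^3t^{-\epsilon}$. By \eqref{holder} and \eqref{along}, the following hold on this event, apart from a set of probability $o(m)$. Throughout $[\rho,\rho+\eta]$ we have $\Delta\ge m/4$, and $S$ is so close to $a$ that $0<S<1$ and $R'(S)\le R'(a)/2$. Also $\Theta_s(X_s)+\Theta_s(Y_s)\le\epsilon\log t$ for at least half of the times in this interval. At those times \eqref{harnack} and $\Delta_s=\int_{X_s}^{Y_s}u_s$ give $u_s(X_s)u_s(Y_s)\ge t^{-\epsilon}\Delta_s^2$. All other contributions to \eqref{Adef} are non-negative. Therefore
\[
\E A(0,r)\ge C^{-1}m\cdot\eta\cdot m^2t^{-\epsilon}=C^{-1}m^6t^{-2\epsilon}.
\]
As $\epsilon$ is arbitrary, \eqref{mbound} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first two variables in the statement are $h^\lambda_{0,t}(0)-t\Lambda(\lambda)$ and $g(0,vt)$. Their upper bounds, and the one for the path, were proved in Section 5.

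Fix a small $\theta>0$, put $r=t^{2/3-\theta}$, and let $0<\epsilon<\theta/10$. Choose $t'=2^nt$ in $[t^3,2t^3]$, so that $r\le(t')^{1/4}$. Proposition \ref{charge} and \eqref{incr}, applied with horizon $t'$, give
\[
\Var\nabla h^\lambda_{0,t'}\ge rt^{-\epsilon}.
\]
Applying Lemma \ref{sandwich}(i) with horizons $t,2t,\dots,t'$ and summing, we obtain
\[
\E\bigl|\nabla h^\lambda_{0,t'}-\nabla h^\lambda_{0,T}\bigr|\le Crt^{-1/3+\epsilon}\qquad\text{for }T=t/2\text{ and }T=t.
\]
By \eqref{incr} this difference is also $\prec\sqrt r$. Its second moment is therefore at most
\begin{equation}\label{error}
Cr^{3/2}t^{-1/3+2\epsilon}=Crt^{2\epsilon-\theta/2}=o(rt^{-\epsilon}).
\end{equation}
Hence $\Var\nabla h^\lambda_{0,T}\ge\frac12rt^{-\epsilon}$ for both values of $T$. By stationarity, $\Var h^\lambda_{0,t}(0)\ge\frac18rt^{-\epsilon}$. Since $\theta$ is arbitrary, this is the first lower bound. The lower bound for the path follows from the inequality $\Var f(0)\prec1+\Eb M$ of Theorem \ref{diffusive}.

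For the tail probability, put $c=vt$ and write
\[
g(r,c+r)-g(0,c)=\bigl\{g(r,c)-g(0,c)\bigr\}+\bigl\{g(r,c+r)-g(r,c)\bigr\}.
\]
By Lemma \ref{sandwich}(i), it is overwhelmingly likely that the first bracket is within $U+2/t$ of $\nabla f^\lambda_{0,t/2}$. Since $\E U=2\delta r$ and $U\prec\sqrt r$, the mean square of the difference is again bounded by \eqref{error}. By \eqref{reversal}, the second bracket is approximated with the same accuracy by a function of the noise during $[t/2,t]$. The two approximations are independent, so the left side has variance at least $\frac14rt^{-\epsilon}$. But $g(r,c+r)$ has the same law as $g(0,c)$. Thus $\Var g(0,vt)\ge\frac1{16}rt^{-\epsilon}$.

Finally we consider $X^*_t$. Lemma \ref{sandwich}(i) and \eqref{incr}, applied to the reversed flow, show that $g(0,vt+x)-g(0,vt)\prec t^{11/60}$ for $|x|\le t^{11/30}$. With $N=\lfloor e^{tI}\rfloor$, it is therefore overwhelmingly likely that
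\[
\log\bigl\{NK_{0,t}\bigl(0,[vt+x,\infty)\bigr)\bigr\}=g(0,vt)-\lambda x+O(t^{1/5})
\]
for all integers $x$ in this range. Given $W$ the particles are independent, so $\PP(X^*_t<z\,|\,W)=\{1-K_{0,t}(0,[z,\infty))\}^N$. Also $X^*_t\prec t$, by a union bound over $N$ Gaussian variables. Since $g(0,vt)\prec t^{1/3}$, we conclude that
\[
X^*_t-vt-g(0,vt)/\lambda\prec t^{1/4}.
\]
Both assertions about $X^*_t$ now follow from those about $g(0,vt)$.
\end{proof}

\section{Generalisations}

The bound \eqref{incr} on increments holds at every positive tilt, and by reflection at every negative one. The restriction to regular tilts comes only from the upper bound in \eqref{curv}. We expect that $\Lambda$ is smooth, in which case Theorem \ref{main} would cover every positive velocity, but we have not proved this. Convergence to the Tracy--Widom laws, as predicted in \cite{LT}, would require in particular the removal of the factors $t^{o(1)}$.

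Our theorem does not include the erosion flow of \cite{HW1}, or the other sticky flows of \cite{HW2}. These are not functionals of a white noise, so Proposition \ref{ibp} needs a substitute. They also have no molecular Brownian motion, which was the source of the convexity \eqref{convex}. They do retain the ordering of paths and the invariance under continuous translations on which our argument rests, and we conjecture that the conclusions of Theorem \ref{main} hold for the erosion flow as well.

\end{document}
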